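\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\CM}{\mathcal C(M)}
\newcommand{\HM}{\mathcal H(M)}
\newcommand{\K}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}
\title[Complete invariants for typical homeomorphisms]{Complete invariants for typical homeomorphisms and continuous maps on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
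We study the conjugacy problem for typical $C^0$ dynamical systems on closed smooth manifolds. We prove that a countable lattice generated by the attractors and the repellers, together with the action of the map on it, is a complete invariant of topological conjugacy on a residual set. This holds for homeomorphisms in every dimension $m\ge2$ other than $4$, and for continuous maps in every dimension. In particular, typical homeomorphisms are classifiable by countable structures, although arbitrary homeomorphisms are not.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the classification, up to topological conjugacy, of typical dynamical systems on a closed connected smooth manifold $M$ of dimension $m\ge1$. Homeomorphisms of the interval can be classified by countable structures, but Hjorth proved that those of the square cannot \cite[Chapter 4]{Hj}. The later results point the same way. For $m\ge2$, diffeomorphisms admit no complete numerical invariants \cite{FG} and no classification by countable structures \cite{P1}; the latter also fails for minimal homeomorphisms of the torus \cite{P2}. These theorems use special families of maps, and leave open whether a classification exists once a meager set is discarded. For diffeomorphisms, questions of this kind are raised in \cite[Section 4]{FG} and \cite[Section 1.1]{BCF}. Here we answer the question in the $C^0$ topology. For other work on typical $C^0$ dynamics see \cite{AA,AHK,CT,Ma}.

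We write $\CM$ for the space of continuous self-maps of $M$ and $\HM$ for the group of homeomorphisms, both with the $C^0$ topology. A property is \emph{typical} if it holds on a dense $G_\delta$ set. Conjugacy on a Borel set of maps is \emph{classifiable by countable structures} if one can assign to each map, in a Borel way, a structure with universe $\mathbb N$, so that two maps are conjugate exactly when their structures are isomorphic. In Subsection \ref{sub-inv} we build from the attractors and repellers of $f$ a countable lattice $\K(f)$ of compact sets. An \emph{isomorphism} $\K(f)\to\K(g)$ is an order isomorphism $\theta$ such that $\theta(f(K))=g(\theta(K))$ for all $K$. We prove the following.

\begin{theorem}\label{main}
Let $m\ge2$, $m\ne4$. There is a conjugacy invariant Borel set $\mathcal R\subset\HM$, containing a dense $G_\delta$ set, such that for $f,g\in\mathcal R$
$$f \text{ is conjugate to } g\iff \K(f)\text{ is isomorphic to }\K(g).$$
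Every isomorphism is induced by a unique conjugacy, and conjugacy on $\mathcal R$ is classifiable by countable structures.
\end{theorem}

Does the same invariant classify non-invertible maps? It does, and no dimension has to be excluded.

\begin{theorem}\label{main2}
For every $m\ge1$, the conclusions of Theorem \ref{main} hold with $\CM$ in place of $\HM$.
\end{theorem}

Thus typical homeomorphisms behave very differently from typical measure preserving transformations and typical unitary operators. In those two settings conjugation is generically turbulent, by Foreman and Weiss \cite{FW} and by Kechris and Sofronidis \cite{KSo}, and Hjorth's theorem \cite[Chapter 3]{Hj} forbids a classification by countable structures on any residual set. The same theorem gives:

\begin{corollary}
If $m\ge2$ and $m\ne4$, the action of $\HM$ on itself by conjugation is not generically turbulent.
\end{corollary}

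We do not settle the case of homeomorphisms in dimension $4$; the restriction is used only in Proposition \ref{prop-normal}. Our results say nothing about the $C^r$ topologies with $r\ge1$.

The basic tool is taken from Catsigeras and Troubetzkoy \cite{CT}, who develop a construction of Abdenur and Andersson \cite{AA}: composing a map with radial contractions of small cells creates \emph{shrinking sets}, which survive all further small perturbations. In \cite{CT} these sets locate Lebesgue almost every point. We have to locate every point, including the points on stable sets of horseshoes, which never fall into a small shrinking set. To reach them we make the dynamics remember the position of a point in its stable leaf until the orbit leaves the horseshoe. The main components of the proof of Theorem \ref{main} are Theorem \ref{thm-class}, Lemmas \ref{lem-segments} and \ref{lem-memory}, and Propositions \ref{prop-normal} and \ref{prop-ind}.

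In Section \ref{sec2} we define the invariant and reduce both theorems to a covering property. Section \ref{sec3} contains two constructions with shrinking sets. Theorem \ref{main2} is proved in Section \ref{sec4}, and Theorem \ref{main} in Sections \ref{sec5} and \ref{sec6}.

\section{The set-up}\label{sec2}

Fix a Riemannian distance on $M$ and let $\rho$ be the uniform distance between maps. It induces a Polish topology on both $\CM$ and $\HM$. Let $\cV$ be the family of finite unions of members of a countable base of $M$.

\subsection{The invariant}\label{sub-inv}
An open set $U$ is \emph{trapping} for $f$ if $f(\ov U)\subset U$; this is an open condition on $f$. Its \emph{basin} is $B_f(U)=\bigcup_{n\ge0}f^{-n}(U)$, its \emph{repeller} is $M\setminus B_f(U)$, and its \emph{attractor} is $\bigcap_{n\ge0}f^n(\ov U)$. Disjoint trapping sets have disjoint basins. Any $V\in\cV$ with $f(\ov U)\subset V\subset U$ is trapping and has the same basin and attractor as $U$. So there are only countably many attractors and repellers, as Conley observed \cite{Co}.

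If $f\in\HM$ and $V$ is trapping for $f^{-1}$, we put $B^-_f(V)=B_{f^{-1}}(V)$. Then $M\setminus B^-_f(V)$ is the attractor of the trapping set $M\setminus\ov V$ of $f$.

\begin{definition}
$\K(f)$ is the smallest family of compact sets which contains the attractors and the repellers of $f$ and which, whenever it contains $K$ and $L$, also contains
$$K\cup L,\quad K\cap L,\quad \ov{K\setminus L},\quad f(K),\quad f^{-1}(K),\quad \ov{\textstyle\bigcup_{n\ge0}f^{-n}(K)},$$
and all relatively clopen subsets of $K$.
\end{definition}

The relatively clopen subsets of $K$ are the sets $K\cap\ov V$ with $V\in\cV$ and $K\cap\partial V=\emptyset$. Hence $\K(f)$ is countable. It contains $\emptyset$ and $M$.

\subsection{Resolved maps}
\begin{definition}
A map $f$ \emph{$\delta$-resolves} a set $Z\subset M$ if $Z$ is covered by finitely many members of $\K(f)$ of diameter less than $\delta$. It is \emph{resolved} if it $\delta$-resolves $M$ for every $\delta>0$.
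\end{definition}

The next result uses Wallman's reconstruction of a compact space from a lattice of closed sets \cite{W}.

\begin{theorem}\label{thm-class}
The resolved maps form a conjugacy invariant Borel subset $\mathcal R$ of $\CM$ (resp.\ $\HM$). For $f,g\in\mathcal R$, the isomorphisms $\K(f)\to\K(g)$ correspond bijectively to the conjugacies from $f$ to $g$. Conjugacy on $\mathcal R$ is classifiable by countable structures.
\end{theorem}

\begin{proof}
The definition of $\K(f)$ is topological. So a conjugacy induces an isomorphism, and by uniform continuity it preserves $\mathcal R$.

Let $f\in\mathcal R$ and put $p_x=\{K\in\K(f):x\in K\}$. If $x\notin L\in\K(f)$, then a small member of $p_x$ is disjoint from $L$. Thus $p_x$ is a maximal proper filter, and $p_x\ne p_y$ for $x\ne y$. By compactness every proper filter is contained in some $p_x$. Hence, if also $g\in\mathcal R$, an isomorphism $\theta$ determines a unique bijection $h$ of $M$ with $h(K)=\theta(K)$ for all $K\in\K(f)$.

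If $F$ is closed and $x\notin F$, the members of a fine cover which meet $F$ have a union that contains $F$ and misses $x$. So every closed set is an intersection of members of $\K(f)$, and likewise for $g$. Therefore $h$ is a homeomorphism. Applying $hf(K)=gh(K)$ to small members of $p_x$ gives $hf(x)=gh(x)$.

Finally, list the countably many formal expressions which define members of $\K(f)$. Index the generators and the clopen subsets by $\cV$, giving an expression the value $\emptyset$ when $V$ is not trapping, or meets $K$ with its boundary, respectively. All our operations are Borel on the hyperspace of compact sets, as are countable intersections. We obtain Borel maps $f\mapsto K_n(f)$ which enumerate $\K(f)$. It follows that $\mathcal R$ is Borel, and so are the relations $K_i(f)\subset K_j(f)$ and $f(K_i(f))=K_j(f)$. For $f\in\mathcal R$ the lattice is infinite, so deleting repetitions yields a structure on $\mathbb N$ which depends on $f$ in a Borel way.
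\end{proof}

It remains to prove that typical maps are resolved.

\subsection{A technical lemma}
We use the boundary bumping theorem: if a continuum is not contained in a closed ball centred at one of its points, then a subcontinuum inside the ball joins the centre to the boundary.

\begin{lemma}\label{lem-comp}
Let $X\in\K(f)$ and let $Z$ be compact. If no continuum $S\subset X$ meeting $Z$ satisfies $\delta/3\le\diam S\le2\delta/3$, then $f$ $\delta$-resolves $X\cap Z$.
\end{lemma}

\begin{proof}
By boundary bumping with balls of radius $\delta/3$, each component of $X$ which meets $Z$ has diameter less than $\delta$. As $X$ is compact, such a component lies in a relatively clopen set of diameter less than $\delta$. Finitely many of these sets cover $X\cap Z$.
\end{proof}

\section{Shrinking sets}\label{sec3}

A \emph{periodic shrinking set} of period $p$ for a map $G$ is the interior $I$ of a closed topological ball such that $\ov I,\dots,G^{p-1}(\ov I)$ are pairwise disjoint and $G^p(\ov I)\subset I$. This is the notion of \cite{CT}, without the condition on diameters. Every neighborhood of $\bigcup_{j<p}G^j(\ov I)$ contains a trapping set which contains $I$: add to $I$ suitably nested small neighborhoods of $G(\ov I),\dots,G^{p-1}(\ov I)$.

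As in \cite{CT}, we create such sets with the \emph{radial contractions} $(s,\theta)\mapsto(s^n,\theta)$ of a ball about one of its interior points. They are the identity on the boundary, and for large $n$ they send a given compact subset of the interior as close to the centre as we wish.

\subsection{Basins which cut all segments}

\begin{lemma}\label{lem-segments}
Let $m\ge2$, let $U$ be trapping for $g\in\HM$ with attractor $A$, and let $N\subset U$ be an open set, identified by a chart with an open subset of $\R^m$. Arbitrarily near $g$ there is $g_0\in\HM$, equal to $g$ on $\ov U$, with the following property. Every nondegenerate straight segment in $N\setminus A$ meets both $B^-_{g_0}(V)$ and $B^-_{g_0}(V')$ for some pair $V,V'$ of disjoint trapping sets of $g_0^{-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the closed set of homeomorphisms equal to $g$ on $\ov U$. Call a rational box $D=Q\times[a,b]$, with any one coordinate written last, \emph{admissible} if it lies in the interior of a box $D^+\subset N$ such that
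$$D^+\cap g^n(D^+)=\emptyset\ \text{ for all } n\ge1,\qquad D^+\cap g^\nu(\ov U)=\emptyset\ \text{ for some }\nu\ge1.$$
All sufficiently small rational boxes around a point of $N\setminus A$ are admissible. A segment \emph{crosses} $D$ if it lies in $D$ and joins $Q\times\{a\}$ to $Q\times\{b\}$. Every nondegenerate segment in $N\setminus A$ contains one which crosses an admissible box.

Let $\mathcal G_D$ be the set of $g'\in\mathcal G$ for which some pair of disjoint trapping sets of $g'^{-1}$ has both basins meeting every segment that crosses $D$. These segments form a compact family, so $\mathcal G_D$ is open in $\mathcal G$. By Baire's theorem it suffices to show that it is dense.

The crossing segments are graphs over $[a,b]$ with bounded slopes. Cover $Q$ by the interiors of finitely many small closed cubes $Q_j$. Choose distinct levels $t_j\in(a,b)$, so close together that the points of any crossing segment at these levels project into the interior of a single $Q_j$. Thicken the sets $Q_j\times\{t_j\}$ to disjoint boxes, and repeat the construction at other levels. We obtain disjoint, arbitrarily small closed balls $b_1,\dots,b_l\subset\inte D^+$, divided into two classes, such that every crossing segment meets a ball of each class.

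Fix $g'\in\mathcal G$ and put $G=g'^{-1}$. The sets $G^i(D^+)$, $i\ge0$, are pairwise disjoint, and $G^\nu(D^+)\cap\ov U=\emptyset$. Enlarge the balls $G^\nu(b_j)$ slightly to disjoint balls $\hat b_j\subset G^\nu(\inte D^+)$, and choose $x_j\in G^\nu(b_j)$. The forward $G$-orbits of the $x_j$ are infinite and pairwise disjoint. Let $p_j$ be a limit point of the orbit of $x_j$. It lies outside $\ov U$ and outside the wandering open sets $G^i(\inte D^+)$. Take small coordinate balls around the $p_j$, any two equal or disjoint, which miss $\ov U$, all the $\hat b_j$, and all the $G^i(b_j)$ with $0\le i<\nu$.

Choose $0<n_j<n_j'$ such that $a_j=G^{n_j}(x_j)$ and $a_j'=G^{n_j'}(x_j)$ lie in the ball around $p_j$. Since $m\ge2$, inside these balls we can join $a_j$ to $a_j'$ by disjoint polygonal arcs which avoid all the other points $G^i(x_k)$, $0\le i\le n_k'$. Thicken the arcs to disjoint closed balls $J_j$ with the same property. Let $I_j\ni a_j,a_j'$ be the interior of a smaller ball, with $\ov{I_j}\subset\inte J_j$.

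Let $h$ be a radial contraction of each $\hat b_j$ about $x_j$ and of each $J_j$ about $a_j$, and the identity elsewhere. Put $G_1=G\circ h$. If the contractions are strong enough, $G_1^{\nu+n_j}(b_j)\subset I_j$, and the $I_j$ are periodic shrinking sets of $G_1$, of periods $n_j'-n_j$, with pairwise disjoint orbits. The two classes of balls therefore lie in the basins of two disjoint trapping sets of $G_1$. Finally, $h$ is close to the identity and is the identity on $\ov U$. So $G_1^{-1}=h^{-1}\circ g'$ belongs to $\mathcal G_D$ and is close to $g'$.
\end{proof}

\subsection{Shrinking towards all the faces of a triangulation}

\begin{lemma}\label{lem-faces}
Let $\B$ be the closed unit ball of $\R^l$, $l\ge0$, and let $\gamma>0$. There are a homeomorphism $\varphi$ of $\B$, moving points by less than $\gamma$, and a finite family $\cP\ni(\emptyset,\emptyset)$ of pairs $(P,P')$ of trapping sets of $\varphi$ with disjoint closures, such that every subset of $\B$ of diameter greater than $\gamma$ meets both members of some pair.
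\end{lemma}

\begin{proof}
Triangulate $\B$ with simplexes of diameter less than $\gamma/4$. In barycentric coordinates put $\varphi(\lambda)_i=\lambda_i^2/\sum_j\lambda_j^2$. This is a homeomorphism which preserves each simplex. Let $\eta=1/(l+2)$, and for a simplex $\sigma$ let $P_\sigma=\{\sum_{i\notin\sigma}\lambda_i<\eta\}$. Since $\sum_j\lambda_j^2\ge1/(l+1)$, on $\ov{P_\sigma}$ we have $\sum_{i\notin\sigma}\varphi(\lambda)_i\le(l+1)\eta^2<\eta$. So $P_\sigma$ is trapping. It contains $\sigma$, and its closure lies within $\gamma/4$ of $\sigma$. If $a\in\sigma$, $a'\in\sigma'$ and $|a-a'|>\gamma$, then $P_\sigma$ and $P_{\sigma'}$ have disjoint closures. Take all such pairs, together with $(\emptyset,\emptyset)$.
\end{proof}

\section{Typical continuous maps are resolved}\label{sec4}

\begin{lemma}\label{lem-image}
For every $\delta>0$, the set of $g\in\CM$ which $\delta$-resolve $g(M)$ has dense interior.
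\end{lemma}

\begin{proof}
Fix $f\in\CM$ and $\e<\delta/9$, with $5\e$ less than the injectivity radius. Choose $\eta<\e$ so that points at distance less than $\eta$ have $f$-images at distance less than $\e$. Take three disjoint finite $\eta$-dense sets $F_1,F_2,F_3$, and disjoint closed balls $b(x)$ of diameter less than $\eta$ around their points. We change $f$ only inside these balls, using Tietze's theorem to extend the values prescribed below.

For $x\in F_i$, $i=1,2$, we let $g$ be constant on a smaller ball around $x$, with value a point of $F_i$ within $\eta$ of $f(x)$. The interiors of these smaller balls form two disjoint trapping sets $V_1,V_2$ of $g$.

For $x\in F_3$ take concentric closed balls $b_0(x)\subset b_1(x)\subset b_2(x)\subset b(x)$, each in the interior of the next. For $i=1,2$ we let $g$ send $\partial b_i(x)$ to a point of $F_i$ within $\eta$ of $f(x)$. We let $g$ map $b_0(x)$ homeomorphically onto the closed $4\e$-ball around $f(x)$, and map $b_1(x)$ into that ball. On the remaining part of every ball $b(x)$, $x\in F_1\cup F_2\cup F_3$, we keep $g$ within $\e$ of $f(x)$. Then $\rho(f,g)\le5\e$.

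Let $g'$ be close to $g$ and let $x\in F_3$. The sets $V_i$ are trapping for $g'$, and $\partial b_i(x)\subset B_{g'}(V_i)$. Hence $b_i(x)\setminus B_{g'}(V_i)$ is clopen in a repeller. Let $K(x)\in\K(g')$ be the union of these two sets. The two basins are disjoint, so $b_1(x)\subset K(x)\subset b(x)$. The set $g'(K(x))\in\K(g')$ has diameter less than $9\e$. By Brouwer's degree it contains the $3\e$-ball around $f(x)$.

A point outside all the $b_1(x)$ is sent by $g$ within $2\e$ of $f(F_3)$, and so by $g'$ into one of these $3\e$-balls. Thus the sets $g'(K(x))$ cover $g'(M)$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main2}}
\begin{proof}
The maps which are constant on some continuum of diameter at least $1/n$ form a closed set. It is nowhere dense, because finite-to-one maps are dense by piecewise linear general position \cite[Chapter 5]{RS}. So a typical $f$ is constant on no nondegenerate continuum, and by Lemma \ref{lem-image} it $\gamma$-resolves $f(M)$ for all $\gamma>0$.

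Given $\delta$, compactness provides $\gamma>0$ such that $\diam f(S)\ge\gamma$ for every continuum $S$ with $\diam S\ge\delta/3$. If $K\in\K(f)$ and $\diam K<\gamma$, Lemma \ref{lem-comp} shows that $f$ $\delta$-resolves $f^{-1}(K)$. Finitely many such preimages cover $M$. Hence $f$ is resolved, and Theorem \ref{thm-class} applies.
\end{proof}

\section{Handles, strips and normal forms}\label{sec5}

\begin{definition}\label{def-normal}
A homeomorphism $g$ is in \emph{normal form up to level $k$} if there are open sets $U_{-1}=\emptyset$ and $U_j=U_{j-1}\cup N_j$, $0\le j\le k$, with the following properties.

(N1) $U_j$ is trapping for $g$, and $g(\ov{U_{j-1}})\cap\ov{N_j}=\emptyset$.

(N2) $\ov{N_j}$ is a finite disjoint union of closed boxes, and $N_j$ is the union of their interiors. Each box has coordinates $(u,y,z)$ ranging over $u\in[-1,1]^j$, $y\in\R^{m-j-1}$ with $|y|\le1$, and $z\in[-1,1]$. For $j=m$ there is only $u$.

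(N3) $\ov{N_j}\cap g^{-1}(\ov{N_j})$ is a finite disjoint union of \emph{strips}. The strip $\alpha$ is the part $\{u\in Q_\alpha\}$ of a box, where $Q_\alpha$ is a closed cube, and it is mapped into a box by
$$g(u,y,z)=(A_\alpha u,\ ry,\ \sigma_\alpha z),\qquad \sigma_\alpha z=c_\alpha\pm rz.$$
Here $A_\alpha$ is affine and multiplies distances by at least $2$, the number $r\in(0,1/2)$ depends only on $j$, and the intervals $\sigma_\alpha[-1,1]$ are at mutual distances greater than $2r$.
\end{definition}

These conditions involve only the restriction of $g$ to $\ov{U_k}$. Put $\Lambda_j=\bigcap_{n\in\mathbb Z}g^n(\ov{N_j})\subset U_j$. Two points of one component of $\Lambda_j$ visit the same strips at all times, so they coincide by (N3). Thus $\Lambda_j$ is compact, invariant and totally disconnected.

The following is a variant of the construction of fitted diffeomorphisms by Shub and Sullivan \cite{Sh,SS}. We need one fact from smoothing theory.

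\smallskip
\noindent(S) \emph{Let $m\ne4$, let $W$ be a smooth $m$-manifold and $F:W\to\R^m$ a homeomorphism. For every continuous $\eta:W\to(0,\infty)$ there is a diffeomorphism $F':W\to\R^m$ with $|F-F'|<\eta$.}
\smallskip

For $m\le3$ see \cite{Mu}. For $m\ge5$, any two smooth structures on a contractible manifold are concordant, and concordance implies arbitrarily small isotopy \cite[Essays I and IV]{KS}.

\begin{proposition}\label{prop-normal}
If $m\ge2$ and $m\ne4$, the homeomorphisms in normal form up to level $m$, with $U_m=M$, are dense in $\HM$.
\end{proposition}

\begin{proof}
Fix $f\in\HM$ and $\e>0$. Take the handle decomposition given by a fine smooth triangulation, a self-indexing Morse function for it, and a descending gradient-like flow $\psi_t$. An orbit visits at most one handle of each index, so we may assume that all orbits have diameter less than $\e$.

Let $\Sigma_k$ be the union of the unstable manifolds of the critical points of index at most $k$. Let $\Sigma^k$ be the union of the stable manifolds of those of index at least $k$. These sets are compact. As $t\to\infty$, the maps $\psi_t$ send a compact set disjoint from $\Sigma^{k+1}$ into any given neighborhood of $\Sigma_k$. Likewise the maps $\psi_{-t}$ send a compact set disjoint from $\Sigma_{k-1}$ into any given neighborhood of $\Sigma^k$.

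A critical point $p$ of index $k$ has an invariant neighborhood $O_p=\{|u||v|<c\}$, with coordinates $u\in\R^k$ and $v=(y,z)\in\R^{m-k}$ in which $\psi_t(u,v)=(e^tu,e^{-t}v)$. For small $c$, the $O_p$ of index $k$ are pairwise disjoint, miss $\Sigma_{k-1}\cup\Sigma^{k+1}$, and have diameter less than $3\e$.

We first modify $f$, for $k=m,m-1,\dots,0$ in turn, to obtain:

\smallskip
\noindent$(T_k)$ $f(\Sigma_{k-1})\cap\Sigma^k=\emptyset$, and $\Sigma_k\cap f^{-1}(\Sigma^k)$ consists of finitely many points $x_\alpha=(u_\alpha,0)\in O_{p_\alpha}$. Near $x_\alpha$,
$$f(u_\alpha+u,y,z)=(J_\alpha u,\ y,\ z_\alpha\pm z)\in O_{q_\alpha}.$$
Here $p_\alpha,q_\alpha$ have index $k$, $J_\alpha$ is the identity or a coordinate reflection, and (for $k<m$) the numbers $z_\alpha$ are distinct.
\smallskip

At stage $k$ we already have $f(\Sigma_k)\cap\Sigma^{k+1}=\emptyset$. So for each $q$ of index $k$, the set $f(\Sigma_k)\cap W^s(q)$ is compact. It lies in a product of open balls $\Omega_q$ with $\ov{\Omega_q}\subset O_q$. All the changes at this stage take place in the sets $f^{-1}(\Omega_q)$ and keep their images. They therefore preserve $(T_j)$ for $j>k$, and move $f$ by less than $3\e$.

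By (S), with $\eta$ small and decreasing fast enough towards the boundary, we can make $f$ a diffeomorphism from $f^{-1}(\Omega_q)$ onto $\Omega_q$. The intersection $f(\Sigma_k)\cap\Sigma^k$ stays in a compact part of $\bigcup_q\Omega_q$. By Sard's theorem, a small translation of that part, cut off inside $\Omega_q$, makes $W^s(q)$ transverse to the images of all unstable manifolds of index at most $k$. Those of smaller index then miss $W^s(q)$, and those of index $k$ meet it in finitely many points $f(x_\alpha)$.

Compose with compactly supported diffeomorphisms of the $\Omega_q$, preserving $W^s(q)$, to move these points to positions $(0,0,z_\alpha)$ with distinct $z_\alpha$. Near $f(x_\alpha)$ the set $f(\Sigma_k)$ is a graph over $u$. We make it horizontal by a diffeomorphism with small support which does not change $u$. The germ of $f$ at $x_\alpha$ is now, up to translations, a germ of a diffeomorphism of the pair $(\R^m,\R^k\times0)$. By the disc theorem for pairs (uniqueness of tubular neighborhoods), we give it the required form by precomposing with a diffeomorphism of small support which preserves $W^u(p_\alpha)$. None of these moves creates new intersections. This proves $(T_k)$.

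Next we choose the boxes. Suppose $U_{k-1}$ is a neighborhood of $\Sigma_{k-1}$ whose closure misses $\Sigma^k$. The compact set $\Sigma_k\setminus U_{k-1}$ is covered by the interiors of the boxes
$$\{u\in[-R,R]^k,\ |y|\le\eta,\ |z|\le\eta\}\subset O_p,\qquad p\text{ of index }k,$$
for some large $R$ and small $\eta$. Let $N_k$ be the union of these interiors. Then $U_k$ is a neighborhood of $\Sigma_k$ whose closure misses $\Sigma^{k+1}$. In particular $U_m=M$.

Put $g=\psi_t\circ f\circ\psi_t$ with $t$ large. Since $f(\Sigma_k)\cap\Sigma^{k+1}=\emptyset$, the set $g(\ov{U_k})$ lies as close to $\Sigma_k$ as we wish. This gives (N1). If $x$ and $g(x)$ lie in $\ov{N_k}$, then $\psi_t(x)$ is near $\Sigma_k$ and $f\psi_t(x)$ is near $\Sigma^k$. So $\psi_t(x)$ is near some $x_\alpha$, and
$$g(u,y,z)=\big(e^tJ_\alpha(e^tu-u_\alpha),\ e^{-2t}y,\ e^{-t}z_\alpha\pm e^{-2t}z\big).$$
Conversely, for large $t$ this formula is valid, with values in $\ov{N_k}$, on the whole strip where its first component lies in $[-R,R]^k$. After rescaling we get (N2) and (N3) with $r=e^{-2t}$, because the distances between the $c_\alpha$ have order $e^{-t}$. Finally, the distance from $g$ to the original $f$ tends to $0$ with $\e$.
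\end{proof}

\section{Typical homeomorphisms are resolved}\label{sec6}

Throughout this section $m\ge2$.

\begin{proposition}\label{prop-ind}
Let $g$ be in normal form up to level $k\le m-1$, and let $\Lambda=\Lambda_0\cup\dots\cup\Lambda_k$. Let $Z\subset B_g(U_k)\setminus\Lambda$ be compact and let $\delta>0$. Then every neighborhood of $g$ contains a nonempty open set of homeomorphisms which $\delta$-resolve $Z$.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=-1$ the set $Z$ is empty. Let $k\ge0$, and write $U=U_k$, $U'=U_{k-1}$, $N=N_k$.

\smallskip
\emph{Step 1: reductions.}
For some $i$, the set $g^i(Z)$ has a compact neighborhood $Z^*$ in $g(U)\setminus\Lambda$. If $g'$ is near $g$ and resolves $Z^*$ finely enough, then taking preimages under $g'^i$ shows that it $\delta$-resolves $Z$. So we may assume $Z\subset g(U)$. Changing $g$ arbitrarily little, and only outside $\ov U$, we may also assume that $g$ satisfies the conclusion of Lemma \ref{lem-segments} for $U$ and $N$.

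Choose a compact set $L\subset U$ with $g(\ov U)\subset\inte L$. Decrease $\delta$ so that the closed $\delta$-neighborhood of $Z$ lies in $\inte L$. The set $T=L\setminus U'$ is a compact subset of $N$; let $N'\subset N$ be a compact neighborhood of it.

Let $C\subset[-1,1]$ be the nonempty compact set with $C=\bigcup_\alpha\sigma_\alpha(C)$, where $\alpha$ runs over the strips of level $k$. If there are no strips, put $C=\{0\}$. Then $C$ is nowhere dense. Put $d(z)=\dist(z,C)\le2$. The separation of the intervals in (N3) gives
\begin{equation}\label{eq-d}
d(\sigma_\alpha z)=r\,d(z).
\end{equation}
For $0<\tau\le1$ define on $\ov N$
$$w(z)=\tau+\frac{d(z)}\tau,\qquad s=\max\{|y|,w(z)\}\le\frac3\tau,\qquad \Phi_\tau(u,y,z)=\frac ys.$$
The map $\Phi_\tau$ takes values in the closed unit ball $\B$ of $\R^{m-k-1}$. It measures the slope of a point in its stable leaf, as seen from $\{0\}\times C$.

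\smallskip
\emph{Step 2: cutting continua of almost constant slope.}
List as $(V_j,V_j')$, $j\ge1$, the pairs of disjoint members of $\cV$ which are trapping for $g^{-1}$. We claim that there are $n\ge1$ and a neighborhood $\cU$ of $g$, in which the first $n$ pairs remain trapping for the inverse map, such that:

\smallskip
\noindent$(*)$ Let $g'\in\cU$ and $\tau\le1/n$. Let $S\subset T$ be a continuum meeting $Z$, with $\diam S\ge\delta/3$, $g'^n(S)\cap U'=\emptyset$ and $\diam\Phi_\tau(S)\le\tau^2$. Then $S$ meets both $B^-_{g'}(V_j)$ and $B^-_{g'}(V_j')$ for some $j\le n$.
\smallskip

Otherwise there are counterexamples $g_n\to g$, $\tau_n\le1/n$ and $S_n$. Passing to a subsequence, the $S_n$ converge to a nondegenerate continuum $S\subset T$ which meets $Z$. Since $U'$ is open and is trapping for $g_n$, no $g^j(S)$ with $j\ge0$ meets $U'$. So each $g^j(S)$ lies in $N$, and hence in a single strip. As the $A_\alpha$ expand, $u$ is constant on $S$.

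Pick $a_n\in\Phi_{\tau_n}(S_n)$. On $S_n$ we have
\begin{equation}\label{eq-slope}
|y-sa_n|\le s\tau_n^2\le3\tau_n.
\end{equation}
After passing to a subsequence there are two cases.

If $a_n/\tau_n\to b$, then $|\Phi_{\tau_n}|<1$ on $S_n$ for large $n$, so $s=w(z)$ there. By \eqref{eq-slope}, $y=b\,d(z)$ on $S$.

If $|a_n|/\tau_n\to\infty$ and $a_n/|a_n|\to b$, then \eqref{eq-slope} and $s\ge d(z)/\tau_n$ show that $d(z)=0$ and $y\in[0,\infty)\,b$ on $S$.

The set $C$ is nowhere dense, and $d$ is piecewise affine on each complementary interval. So in both cases every nondegenerate subcontinuum of $S$ contains a nondegenerate segment.

A point $x\in S\cap Z$ is not in the attractor $A$ of $U$. Otherwise its full orbit would lie in $U\setminus U'\subset N$, and $x$ would belong to $\Lambda_k$. By boundary bumping near $x$, the continuum $S$ contains a nondegenerate segment in $N\setminus A$. By Lemma \ref{lem-segments}, it meets $B^-_g(V_j)$ and $B^-_g(V_j')$ for some $j$. But then $S_n$ meets $B^-_{g_n}(V_j)$ and $B^-_{g_n}(V_j')$ for all large $n$. This contradiction proves the claim.

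\smallskip
\emph{Step 3: the perturbation.}
Fix $n$ as in $(*)$. Choose a compact neighborhood $L'$ of $\ov{U'}$ with $g(L')\subset U'$, and put
$$E=T\cap g^{-1}(L'),\qquad Z'=E\cup\big(Z\cap g^{-n-1}(L')\big).$$
The set $Z'$ is compact, lies in $B_g(U')$, and misses $\Lambda_0\cup\dots\cup\Lambda_{k-1}$. Shrink $\cU$ so that it is open, lies in the given neighborhood of $g$, and every $g'\in\cU$ satisfies:

\smallskip
(a) $g'(\ov U)\subset\inte L$, $\ g'(\ov{U'})\subset U'\setminus\ov N$, and $Z'\subset B_{g'}(U')$;

(b) if $x\in T$ and $g'(x)\in U'$, then $x\in E$;

(c) if $x\in Z$ and $g'^{n+1}(x)\in U'$, then $x\in Z'$.
\smallskip

Let $\varphi$ and $\cP$ be given by Lemma \ref{lem-faces} with $\gamma=\tau^2$, and write $\Phi=\Phi_\tau$. In Lemma \ref{lem-memory} below we show that, for some $\tau\le1/n$, there is $g_1\in\cU$, equal to $g$ on $\ov{U'}$, such that
\begin{equation}\label{eq-memory}
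x\in T,\ \ g_1(x)\in\ov N\quad\Longrightarrow\quad\Phi(g_1(x))=\varphi(\Phi(x)).
\end{equation}
Each member $P$ of a pair of $\cP$ is trapping for $\varphi$. So there is a neighborhood $\cU_1\subset\cU$ of $g_1$ such that, for all $g'\in\cU_1$ and all these $P$:

\smallskip
(d) if $x\in T$, $\Phi(x)\in\ov P$ and $g'(x)\in N'$, then $\Phi(g'(x))\in P$.
\smallskip

Choose $\delta'\le\delta$ so that every set of diameter less than $\delta'$ which meets $T$ lies in $N'$ and, for each $(P,P')\in\cP$, misses $\Phi^{-1}(\ov P)$ or $\Phi^{-1}(\ov{P'})$. The map $g_1$ is in normal form up to level $k-1$, with the same sets $\Lambda_j$, and $Z'\subset B_{g_1}(U')$. By the induction hypothesis, $\cU_1$ contains a nonempty open set of homeomorphisms which $\delta'$-resolve $Z'$. Fix any $g'$ in this open set. We will show that it $\delta$-resolves $Z$.

\smallskip
\emph{Step 4: reading the slope.}
Fix a finite cover of $E$ by members of $\K(g')$ which meet $E$ and have diameter less than $\delta'$. For a member $P$ of a pair of $\cP$, let $E_P\subset N'$ be the union of the sets of this cover which miss $\Phi^{-1}(\ov P)$. Then $E\subset E_P\cup E_{P'}$ for each pair $(P,P')$. By (a) and (d), the open set
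$$\hat P=U'\cup\{x\in N\cap\inte L:\Phi(x)\in P\}$$
is trapping for $g'$. Therefore
$$X_P=\big(M\setminus B_{g'}(\hat P)\big)\ \cup\ \ov{\textstyle\bigcup_{j>n}g'^{-j}(E_P)}$$
belongs to $\K(g')$. We check two properties.

\smallskip
(i) \emph{If $x\in X_P\cap\inte L$, then $x\in T$, $g'^n(x)\notin U'$ and $\Phi(x)\notin P$.}

This is clear if $x\notin B_{g'}(\hat P)$. Suppose that $x\in\inte L$ and $g'^j(x)\in E_P$ with $j>n$. By (a), $g'^{j-1}(x)\notin U'$, so the points $x,\dots,g'^{j-1}(x)$ all lie in $T$. If $\Phi(x)\in P$, then (d) gives $\Phi(g'^j(x))\in P$, contrary to the definition of $E_P$. The three conclusions together define a closed set, so they pass to limit points in the open set $\inte L$.

\smallskip
(ii) \emph{If $x\in Z$ and $g'^{n+1}(x)\notin U'$, then $x\in X_P\cup X_{P'}$ for every $(P,P')\in\cP$.}

If the orbit of $x$ never enters $U'$, it cannot enter both trapping sets $\hat P$ and $\hat P'$, since their intersection is $U'$. Otherwise, let $g'^j(x)$ be its last point outside $U'$. Then $j>n$, and $g'^j(x)\in E\subset E_P\cup E_{P'}$ by (b).

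\smallskip
\emph{Step 5: conclusion.}
For each pair of $\cP$ choose one of $X_P$ and $X_{P'}$. For each $j\le n$ choose one of the attractors $M\setminus B^-_{g'}(V_j)$ and $M\setminus B^-_{g'}(V_j')$; note that their union is $M$. Let $X\in\K(g')$ be the intersection of the chosen sets. By (ii) and (c), the finitely many sets $X$ obtained in this way cover $Z\setminus Z'$.

Suppose $S\subset X$ is a continuum meeting $Z$ with $\delta/3\le\diam S\le2\delta/3$. Then $S\subset\inte L$. By (i), $S\subset T$, $g'^n(S)\cap U'=\emptyset$, and $\Phi(S)$ misses a member of each pair of $\cP$. Lemma \ref{lem-faces} gives $\diam\Phi(S)\le\tau^2$. By $(*)$, $S$ meets both $B^-_{g'}(V_j)$ and $B^-_{g'}(V_j')$ for some $j\le n$, contrary to the definition of $X$.

So $g'$ $\delta$-resolves each $X\cap Z$, by Lemma \ref{lem-comp}. It also $\delta$-resolves $Z'$, and hence $Z$. This proves the proposition, given the following lemma.
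\end{proof}

\begin{lemma}\label{lem-memory}
With the notation above, for every sufficiently small $\tau$ there is $g_1\in\HM$, equal to $g$ on $\ov{U'}$, which satisfies \eqref{eq-memory}. Moreover $g_1\to g$ as $\tau\to0$.
\end{lemma}

\begin{proof}
We use this consequence of the deformation theorem of Edwards and Kirby \cite[Theorem 5.1]{EK}. Let $K\subset O\subset M$, with $K$ compact and $O$ open. An embedding $e:O\to M$ sufficiently close to the inclusion agrees on $K$ with a homeomorphism $h$ of $M$ supported in $O$, and $h$ can be taken to tend to the identity as $e$ tends to the inclusion.

By (N1), for small $\eta>0$ the compact set
$$K=\{x\in T:\dist(g(x),\ov N)\le\eta\}$$
lies in $N\setminus\ov{U'}$. Fix an open set $O\supset K$ with $\ov O\subset N\setminus\ov{U'}$. Put $\kappa=(1-r)\tau/r$. Recalling that $y=s\Phi$, define in each box
$$e(u,y,z)=(u,\tilde y,z),\qquad\tilde y=(s+\kappa)\,\varphi(\Phi).$$
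Either $s=w(z)$, or $s>w(z)$ and $|\varphi(\Phi)|=|\Phi|=1$, since $\varphi$ preserves the boundary sphere. In both cases
\begin{equation}\label{eq-max}
\max\{|\tilde y|,\ w(z)+\kappa\}=s+\kappa.
\end{equation}
Thus $s$ and $\Phi$ can be recovered from $(\tilde y,z)$, and $e$ is continuous and injective. Also
$$|\tilde y-y|\le s\tau^2+\kappa\le3\tau+\tau/r.$$
So for small $\tau$ the map $e$ embeds $O$ in $N$, and it tends to the inclusion as $\tau\to0$. Take $h$ as above and put $g_1=g\circ h$. Then $g_1=g$ on $\ov{U'}$ and $g_1\to g$.

Suppose that $\rho(g,g_1)<\eta$, that $x\in T$, and that $g_1(x)\in\ov N$. Then $x\in K$, so $h(x)=e(x)$, and this point lies in a strip $\alpha$. Hence $g_1(x)=(A_\alpha u,r\tilde y,\sigma_\alpha z)$. By \eqref{eq-d},
$$w(\sigma_\alpha z)=\tau+r\,d(z)/\tau=r\big(w(z)+\kappa\big).$$
Together with \eqref{eq-max} this gives
$$\Phi(g_1(x))=\frac{r\tilde y}{r(s+\kappa)}=\varphi(\Phi(x)).\qedhere$$
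\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
\begin{proof}
Fix $\delta>0$, and let $g$ be in normal form up to level $m$ with $U_m=M$. The compact set $\Lambda_0\cup\dots\cup\Lambda_m$ is totally disconnected. So it has an open neighborhood $O$ whose closure is a finite disjoint union of compact sets of diameter less than $\delta$. Put $Z=M\setminus O$. A point outside $B_g(U_{m-1})$ has its full orbit in $N_m$, and so belongs to $\Lambda_m$. Hence Proposition \ref{prop-ind} applies to $Z$ with $k=m-1$.

Suppose that $g'$ $\delta$-resolves $Z$, and let $Y\in\K(g')$ be the union of the corresponding cover. Then $\ov{M\setminus Y}\in\K(g')$ is contained in $\ov O$. It is therefore a finite union of relatively clopen sets of diameter less than $\delta$, and $g'$ $\delta$-resolves $M$.

By Proposition \ref{prop-normal}, the homeomorphisms which $\delta$-resolve $M$ thus contain an open dense subset of $\HM$. Taking $\delta=1,1/2,1/3,\dots$ shows that a typical homeomorphism is resolved. Theorem \ref{thm-class} completes the proof.
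\end{proof}

\end{document}
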